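\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title[Laws and Hausdorff dimension]{Groups of positive Hausdorff dimension\\
acting on rooted trees satisfy no law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of a closed group of automorphisms of a regular rooted
tree measures the growth of the groups induced on the levels. We prove that a
group of positive dimension satisfies no non-trivial law, and that its random
elements almost surely generate a free group. This solves a problem of
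{\sc Ab\'ert} and {\sc Vir\'ag}. The result is derived from a theorem on
trajectories of words in finite imprimitive permutation groups, which yields
explicit bounds. We also show that a group of $p$-adic automorphisms of positive
dimension involves every finite $p$-group, and so satisfies no pro-$p$ identity.
\vskip1ex\noindent
MSC2020: 20E08, 20E10, 20E18, 20B05, 20P05.\\
Keywords: rooted trees, Hausdorff dimension, group laws, word maps, bases.
\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be the infinite rooted tree in which every vertex has $m\ge2$ children,
and let $\Omega_d$ be its $d$-th level. A subgroup $G$ of $\Aut(T)$ induces a
finite permutation group $G_d$ on $\Omega_d$. When $G$ is closed, its
\emph{Hausdorff dimension} is given by
$$
\dim_H(G)=\liminf_{d\to\infty}\frac{\log|G_d|}{\log|\Aut(T)_d|}
$$
(see \cite{abercrombie} and \cite{barnea}). It is positive precisely when
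$\log|G_d|\ge cm^d$ for some $c>0$ and all large $d$. For a prime $m=p$, the
iterated wreath product $\Gamma(p)\le\Aut(T)$ of cyclic groups of order $p$ is
called the group of \emph{$p$-adic automorphisms}. A word $w=w(x_1,\dots,x_k)$ in
a free group is a \emph{law} in $G$ if $w(\ov g)=1$ for all $\ov g\in G^k$.

The systematic study of the relation between dimension and algebraic structure
began with the paper \cite{av} of {\sc Ab\'ert} and {\sc Vir\'ag}. They showed that
solvable subgroups of $\Gamma(p)$ have dimension zero, and they found free
subgroups in the case of full dimension. The following problem goes back to
their work (see also \cite{questions}).

\begin{problem}
Can a closed subgroup of $\Gamma(p)$ of positive Hausdorff dimension satisfy a
non-trivial law? Must it contain a non-abelian free subgroup?
\end{problem}

Answers are known under additional hypotheses. {\sc Ab\'ert} \cite{abert} proved
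that a permutation group satisfies no law if the pointwise stabilizer of every
finite set moves all the remaining points. This covers the weakly branch groups,
acting on the boundary of $T$. The closest result that we know of is due to
{\sc Fari\~na-Asategui} \cite{farina}, who excluded laws in \emph{self-similar}
groups of positive dimension. He also showed that a group of positive dimension
need not be weakly branch.

We shall solve the problem for all regular trees, with no assumption of
self-similarity or transitivity.

\begin{thmA}
Let $G$ be a closed group of automorphisms of a regular rooted tree with
$\dim_H(G)>0$. Then $G$ satisfies no non-trivial law. Moreover, for every $k$,
almost every $k$-tuple in $G^k$ (with respect to Haar measure) freely generates a
free group.
\end{thmA}

In the terminology of {\sc Larsen} and {\sc Shalev} \cite{ls}, the group $G$ is
\emph{randomly free}. They established this property for groups with infinitely
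many non-isomorphic non-abelian upper composition factors, a hypothesis which no
closed subgroup of $\Aut(T)$ satisfies. For recent work on Engel words in groups
with large wreath product quotients, see \cite{heras}.

Theorem A follows from a quantitative statement, which holds for every
\emph{spherically homogeneous} tree. By this we mean that all vertices in
$\Omega_{d-1}$ have the same finite number $m_d\ge2$ of children. A \emph{base} of
a permutation group $K$ is a set of points with trivial pointwise stabilizer, and
$b(K)$ denotes the least size of a base. We call the kernel $K_d=K_d(G)$ of
$G_d\to G_{d-1}$, acting on $\Omega_d$, the $d$-th \emph{layer} of $G$, and we put
$$
\tau(G)=\sum_{d\ge1}\frac{b(K_d)}{|\Omega_d|}.
$$
The same notation will be used for trees of finite height.

\begin{thmB}
Let $G$ be a closed group of automorphisms of a spherically homogeneous rooted
tree, and let $w$ be a non-trivial reduced word of length $n$. If some fiber of
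the word map $w\colon G^k\to G$ has Haar measure $\rho>0$, then
$$
\tau(G)\le 11n^2+2\log_2(1/\rho).
$$
In particular, if $w$ is a law in $G$, then
$$
\sum_{d\ge1}\frac{b(G_d)}{|\Omega_d|}\le22n^2
\qquad\text{and, when all $m_d$ equal $m$,}\qquad
\sum_{d\ge1}\frac{\log_m|G_d|}{m^d}\le22n^2 .
$$
\end{thmB}

Summability cannot be replaced here by a rate of decay. Indeed, choose pairwise
incomparable vertices $v_i\in\Omega_i$ in the binary tree, and integers $d_i\ge i$
growing as fast as we please. Interchanging the two subtrees at each vertex of
level $d_i$ below $v_i$, independently for all these vertices, gives an abelian
group with $\log_2|G_d|/2^d\ge2^{-i-1}$ for $d=d_i+1$. On the other hand, we do not
claim that the term $n^2$ is optimal. The groups $\Gamma(2)_h$, of exponent $2^h$,
show only that it cannot be lowered below the order of $\log n$.

Theorem B is in turn a consequence of a result about finite permutation groups,
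for which we need some more notation. If $w=y_1\cdots y_n$ is reduced, with
$y_i\in\{x_1^{\pm1},\dots,x_k^{\pm1}\}$, we write $w_i=y_1\cdots y_i$ and $w_0=1$.
The \emph{trajectory} of a point $\omega$ under $w$ and $\ov g$ is the sequence
$\omega w_0(\ov g),\dots,\omega w_n(\ov g)$.

\begin{defi}
A \emph{tower} of height $h$ for a finite group $G$ is a sequence of $G$-maps
$\Omega_h\to\dots\to\Omega_1\to\Omega_0$ between transitive, not necessarily
faithful, $G$-sets. The groups $G_d$ and $K_d$ are defined as above. The
\emph{density} of level $d\ge1$ is $\beta_d=b(K_d)/|\Omega_d|$, and the level is
\emph{$\beta$-thick} if $\beta_d\ge\beta$.
\end{defi}

\begin{thmC}
Suppose that a tower of height $h$ for the finite group $G$ has $t$ levels which
are $\beta$-thick, where $0<\beta\le1$. Let $w$ be a non-trivial reduced word of
length $n$, let $\ov g\in G^k$ be uniformly distributed, and put
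$\varepsilon=(16/\beta)^{n^2}2^{-t/2}$. Then, for all $\omega,\omega'\in\Omega_h$,
\begin{enumerate}
\item[(i)] $\omega w(\ov g)=\omega'$ with probability at most $\varepsilon$;
\item[(ii)] the points $\omega w_0(\ov g),\dots,\omega w_n(\ov g)$ are pairwise
distinct with probability at least $1-\varepsilon$.
\end{enumerate}
\end{thmC}

Our model is \cite[Theorem C]{flp}, where {\sc Fumagalli}, {\sc Leinen} and
{\sc Puglisi} obtain trajectories without repetitions in groups of large nonsolvable
length (see \cite{flp2} for the Fitting height). We take from them the central
step: the variable in the last letter of $w$ is multiplied by an element of a
normal subgroup, so as to move the end of the trajectory. This idea goes back to
{\sc Bhattacharjee} \cite{bhatta}, and it also underlies \cite{abert}. In
\cite{flp} the required element is supplied by a direct product decomposition,
which a thick layer need not have. Our substitute is the observation that, in a
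thick layer, all short dependencies of a given point pass through a bounded set.
A random trajectory misses this set, by induction on the length of the word. The
classification of finite simple groups is not used.

A linear form of the same step excludes identities which are not given by finite
words. A \emph{pro-$p$ identity} of a pro-$p$ group $G$ is a non-trivial element of
a free pro-$p$ group of finite rank which is killed by every continuous
homomorphism to $G$.

\begin{thmD}
Let $G$ be a closed subgroup of $\Gamma(p)$ with $\dim_H(G)>0$. Then every finite
$p$-group is a continuous quotient of an open subgroup of $G$. In particular, $G$
satisfies no pro-$p$ identity.
\end{thmD}

The free subgroups in Theorem A are abstract ones. We do not decide the stronger
question whether the group in Theorem D must contain a non-abelian free
\emph{pro-$p$} subgroup.

\section{Preliminaries on bases and towers}

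Groups act on the right, and $K_{(A)}$ is the pointwise stabilizer of the set $A$
in $K$. Our first lemma is a version for permutation groups of the fact that a
code has small rate when each coordinate can be recovered from many disjoint
small sets \cite{tamo}. The sampling argument is in the manner of {\sc Katz} and
{\sc Trevisan} \cite{katz}.

\begin{lemma}\label{hitting}
Let $K$ be a normal subgroup of a finite transitive group
$G\le\mathrm{Sym}(\Omega)$, with $b(K)\ge\beta|\Omega|>0$, and let $n\ge1$. For
every $\omega\in\Omega$ there is a set $Z(\omega)$ of at most $n(2/\beta)^n$ points
with the following property: if $|A|<n$ and $K_{(A)}$ fixes $\omega$, then $A$ meets
$Z(\omega)$.
\end{lemma}

\begin{proof}
Say that $A$ \emph{determines} $\omega$ if $\omega\notin A$, $|A|<n$ and $K_{(A)}$
fixes $\omega$. Such a set is non-empty, because a non-trivial normal subgroup of a
transitive group has no fixed point. Let $M$ be the largest number of pairwise
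disjoint sets determining $\omega$. Since $K$ is normal, $M$ does not depend on
$\omega$. Let $Z(\omega)$ consist of $\omega$ and the points of $M$ such sets. By
maximality, it has the stated property.

To bound $M$, put $q=\beta/2$, and form a random set $S$ by including each point
of $\Omega$ independently with probability $q$. Let $S'$ be the set of points
moved by $K_{(S)}$. Then $S\cup S'$ is a base of $K$. If $\omega\in S'$, then none
of the $M$ disjoint sets determining $\omega$ lies in $S$, and this has
probability at most $\exp(-Mq^{n-1})$. Taking the expected size of $S\cup S'$, we
obtain
$$
2q=\beta\le q+\exp(-Mq^{n-1}).
$$
Hence $Mq^{n-1}\le\ln(1/q)\le1/q$, and
$|Z(\omega)|\le1+(n-1)M\le nq^{-n}$.
\end{proof}

The next lemma will remove the need for transitivity.

\begin{lemma}\label{orbit}
Let $G$ be a group of automorphisms of a spherically homogeneous tree of finite
height $h$. There is a leaf $\omega$ such that the $G$-orbits of $\omega$ and of
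its ancestors form a tower whose densities have sum at least $\tau(G)$.
\end{lemma}

\begin{proof}
For an orbit $O\subseteq\Omega_d$, let $K_O$ be the group induced on $O$ by those
elements of $G$ which fix the parent of every vertex in $O$. It contains the
restriction of $K_d$ to $O$. So a union of bases of the groups $K_O$ is a base of
$K_d$. If the leaf $\omega$ is chosen uniformly, then its ancestor in $\Omega_d$
is uniform too. The expected density of level $d$ in the tower of $\omega$ is
therefore
$$
\sum_O\frac{|O|}{|\Omega_d|}\cdot\frac{b(K_O)}{|O|}\ \ge\ \frac{b(K_d)}{|\Omega_d|}.
$$
Summation over $d$ gives the claim.
\end{proof}

\begin{lemma}\label{compare}
Let $G$ be a group of automorphisms of a spherically homogeneous tree. For every
$h$ we have $\sum_{d=1}^h b(G_d)/|\Omega_d|\le2\tau(G_h)$. If all $m_d$ equal $m$,
then also $\sum_{d=1}^h m^{-d}\log_m|G_d|\le2\tau(G_h)$. In particular,
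$\dim_H(G)>0$ implies $\liminf_h\tau(G_h)/h>0$.
\end{lemma}

\begin{proof}
Let $s_d=\sum_{j=1}^d b(K_j)$. A base of $K_d$, together with one child of each
point in a base of $G_{d-1}$, is a base of $G_d$. Thus $b(G_d)\le s_d$. In the
regular case the orbits of $K_j$ have size at most $m$, so that
$|K_j|\le m^{b(K_j)}$ and $\log_m|G_d|\le s_d$. Finally,
$|\Omega_d|\ge2^{d-j}|\Omega_j|$ for $d\ge j$, whence
$\sum_{d=1}^h s_d/|\Omega_d|\le2\tau(G_h)$.
\end{proof}

If $K$ is a $p$-group whose orbits have size at most $p$, then every step in the
stabilizer chain of a minimal base has index $p$. In this case
\begin{equation}\label{pbase}
b(K)=\log_p|K|.
\end{equation}

\section{Free actions on the boundary and strategy of the proof}
\label{sec:strategy}

One might hope to prove Theorem A by applying the criterion of \cite{abert} to the
boundary of the tree. The following example, which is not needed later, shows
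why we must work on finite levels.

\begin{lemma}
There is a closed pro-$p$ group of automorphisms of the $p$-ary tree which has
positive Hausdorff dimension and acts freely on the boundary.
\end{lemma}

\begin{proof}
We construct $p$-groups $G_d$ with core-free subgroups $S_d$ of index $p^d$, and
epimorphisms $G_d\to G_{d-1}$ mapping $S_d$ into $S_{d-1}$. Let $\Omega_d$ be the
set of cosets of $S_d$, and start with $G_0=1$. If $d$ is odd or $d=2$, let $G_d$
be the wreath product $C_p\wr G_{d-1}$ acting on $\F_p\times\Omega_{d-1}$, and let
$S_d$ be the stabilizer of $(0,S_{d-1})$. If $d\ge4$ is even, then $S_{d-1}\ne1$.
Take the least $j$ for which $S_{d-1}$ has non-trivial image in $G_j$. Put
$G_d=G_{d-1}$, and let $S_d$ be the preimage in $S_{d-1}$ of a maximal subgroup of
this image.

The inverse limit $G$ is transitive on the boundary of the tree with levels
$\Omega_d$, and $\log_p|G_d|\ge p^{d-2}$ for $d\ge1$. For fixed $j$, the images of
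the groups $S_d$ in $G_j$ decrease, and the even steps eventually make them
trivial. Hence the ray $(S_d)_{d\ge0}$ has trivial stabilizer in $G$.
\end{proof}

Consider now a tower for a finite group $G$. For $j\ge1$ we define
$$
a_d(j)=\max\ \Prob\big[\,\omega u(\ov g)=\omega'\,\big],
$$
where $\ov g\in G^k$ is uniform, and the maximum is taken over all
$\omega,\omega'\in\Omega_d$ and all non-trivial reduced words $u$ of length at most
$j$. We set $a_d(0)=0$. Projection to $\Omega_{d-1}$ shows that
\begin{equation}\label{mono}
a_d(j)\le a_{d-1}(j).
\end{equation}
Thus nothing is lost at levels like the even ones in the example. We shall see
that each thick level halves $a_d(j)$, up to an error controlled by shorter
words. For this induction it is essential to allow every end point $\omega'$, and
not only $\omega'=\omega$.

The following remark lets us view a trajectory from any one of its points.

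\begin{lemma}\label{reroot}
Let $\Omega$ be a transitive $G$-set, let $u$ be a word, and let
$E\subseteq\Omega\times G^k$ be invariant under the maps
$(\omega,\ov g)\mapsto(\omega x,\ov g^{\,x})$ for $x\in G$. Then
$\Prob[(\omega,\ov g)\in E]$ is the same for every fixed $\omega$. If $\omega$ is
uniform and independent of $\ov g$, then so is $\omega u(\ov g)$.
\end{lemma}

\begin{proof}
Conjugation preserves the uniform distribution on $G^k$, and $u(\ov g)$ permutes
$\Omega$ for every fixed $\ov g$.
\end{proof}

\section{Proof of Theorem C: the passage through a thick level}

\begin{prop}\label{step}
Suppose that level $d$ of a tower for $G$ is $\beta$-thick. Let $n\ge1$ and
$B=n^2(2/\beta)^n$. Then
$$
a_d(j)\le\tfrac12\,a_{d-1}(j)+B\,a_{d-1}(j-1)\qquad\text{for }\ 1\le j\le n.
$$
\end{prop}

\begin{proof}
We may replace $G$ by $G_d$, and we write $K=K_d$. Let $u=y_1\cdots y_r$ be reduced,
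with $1\le r\le j$, and fix $\omega,\omega'\in\Omega_d$. Permuting and inverting
variables does not change the distribution of $\ov g$, so we may assume that
$y_r=x_1$. Put
$$
\omega_i=\omega u_i(\ov g)\qquad\text{and}\qquad A=\{\omega_0,\dots,\omega_{r-2}\},
$$
where $A$ is empty if $r=1$. We call $\ov g$ \emph{good} if $K_{(A)}$ moves
$\omega_{r-1}$, and \emph{bad} otherwise.
\vskip1ex

{\bf Step 1.} \emph{The tuple $\ov g$ is bad with probability at most
$B\,a_{d-1}(j-1)$.}

Since $K$ is normal in $G$, Lemma \ref{reroot} applies to this event. So we may
compute its probability with $\omega$ uniform and independent of $\ov g$, and then
$\omega_{r-1}$ is independent of $\ov g$ as well. Condition on
$\omega_{r-1}=\alpha$. If $\ov g$ is bad, Lemma \ref{hitting} gives an index
$i\le r-2$ such that
$$
\omega_i=\alpha\,(y_{i+1}\cdots y_{r-1})^{-1}(\ov g)\ \in\ Z(\alpha).
$$
The word occurring here is non-trivial and reduced, of length at most $j-1$, and
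the set $Z(\alpha)$ does not depend on $\ov g$. The conditional probability is
therefore at most $(r-1)\,|Z(\alpha)|\,a_d(j-1)\le B\,a_d(j-1)$. Now apply
\eqref{mono}.
\vskip1ex

{\bf Step 2.} \emph{The probability that $\ov g$ is good and $\omega_r=\omega'$ is
at most $\frac12a_{d-1}(j)$.}

The point $\omega$ is fixed again. For a good tuple $\ov g$, consider the set
$$
\mathcal C(\ov g)=\big\{(cg_1,g_2,\dots,g_k)\ \big|\ c\in K_{(A)}\big\}.
$$
We claim that all its members give the same points $\omega_0,\dots,\omega_{r-1}$.
Let $1\le i\le r-1$. If $y_i=x_1$, then $\omega_{i-1}\in A$, and so
$\omega_{i-1}cg_1=\omega_i$. If $y_i=x_1^{-1}$, then $i\le r-2$, because $u$ is
reduced. In this case $\omega_i\in A$ and $\omega_icg_1=\omega_{i-1}$. The other
letters are not affected, and the claim follows.

In particular, all members of $\mathcal C(\ov g)$ are good and have the same set
$A$. Hence the sets $\mathcal C(\ov g)$ partition the good tuples. On
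$\mathcal C(\ov g)$ the end point of the trajectory is $\omega_{r-1}cg_1$. It is
uniformly distributed on a set of at least two points, so it equals $\omega'$ for
at most half of the members.

Let $\pi\colon\Omega_d\to\Omega_{d-1}$ be the given map. All members of
$\mathcal C(\ov g)$ act in the same way on $\Omega_{d-1}$. So, if the end point
$\omega'$ occurs at all, then every member $\ov g'$ satisfies
$\pi(\omega)u(\ov g')=\pi(\omega')$. The tuples with this property form a
proportion at most $a_{d-1}(j)$ of $G^k$. This proves Step 2, and the proposition
follows by adding the two bounds.
\end{proof}

\section{Proof of Theorem D: identities of permutation modules}

Let $H$ be a finite $p$-group and $M$ an $\F_pH$-module. A polynomial $f$ in the
free associative algebra $\F_p\langle X_1,\dots,X_k\rangle$ is an \emph{identity}
of $M$ if
$$
f[\ov g]=f(g_1-1,\dots,g_k-1)
$$
annihilates $M$ for all $\ov g\in H^k$. The \emph{order} of a non-zero polynomial
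is the least degree of a monomial occurring in it.

{\bf In this section, $\Omega_h\to\dots\to\Omega_0$ is a tower for $H$ in which
$\Omega_0$ is a single point and all fibers have size $1$ or $p$.}
We call it a \emph{$p$-tower}. The permutation module $M_d$ consists of the
functions $\Omega_d\to\F_p$, with $(\varphi g)(\omega)=\varphi(\omega g^{-1})$. We
regard $M_{d-1}$ as a submodule of $M_d$.

The first lemma is the linear counterpart of Step 2 above. The computation is
that of the free differential calculus of {\sc Fox} \cite{fox}.

\begin{lemma}\label{derive}
Suppose that $f=\sum_iX_if_i$ is an identity of $M_e$, where $e\ge1$. Then
$M_{e-1}$ has a submodule $V$ of dimension $\log_p|K_e|$ of which every $f_i$ is
an identity.
\end{lemma}

\begin{proof}
We may assume that $K_e\ne1$. The stabilizer of a point of $\Omega_{e-1}$ then
induces a cyclic group of order $p$ on its fiber. Label this fiber by $\F_p$ so
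that the cyclic group acts by translations, and transport the labels to the other
fibers by a transversal. Every element of $H$ now maps fibers to fibers by
translations. So the label function $\lambda\in M_e$ satisfies
$\lambda(g-1)\in M_{e-1}$ for all $g\in H$.

Let $N$ be the kernel of $H$ on $\Omega_{e-1}$. Since $N$ acts trivially on
$M_{e-1}$, the map $c\mapsto\lambda(c-1)$ is a homomorphism from $N$ to $M_{e-1}$.
Its kernel is the kernel of $H$ on $\Omega_e$, so its image $V$ is isomorphic to
$K_e$. Moreover, $V$ is a submodule, because
$$
\lambda(c-1)g=\lambda g\,(c^g-1)=\lambda(c^g-1).
$$
For every $\ov g\in H^k$ we have
$$
0=\lambda f[\ov g]=\sum_j\lambda(g_j-1)\,f_j[\ov g].
$$
Replace $g_i$ by $cg_i$, where $c\in N$. The operators $f_j[\ov g]$ on $M_{e-1}$
remain the same, while $\lambda(g_i-1)$ increases by $\lambda(c-1)g_i$.
Subtraction gives $\lambda(c-1)g_i\,f_i[\ov g]=0$. Since $Vg_i=V$, the claim
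follows.
\end{proof}

For $i<j$ and $v\in\Omega_i$, the descendants of $v$ in $\Omega_i,\dots,\Omega_j$
form a $p$-tower for the stabilizer $H_v$. We call it the \emph{local tower} of
the interval $(i,j]$. Up to isomorphism it does not depend on $v$. For $i<d\le j$,
the group $K_d$ embeds in a direct product of $|\Omega_i|$ copies of the
corresponding local layer. By \eqref{pbase}, the densities of the local tower are
therefore at least $\beta_{i+1},\dots,\beta_j$.

The filtration argument in the next lemma is familiar from the study of mod $p$
Betti numbers in towers of coverings (compare \cite{blls}).

\begin{lemma}\label{drop}
Let $f$ be an identity of a submodule $V$ of $M_{e-1}$. Suppose that
$\{1,\dots,e-1\}$ contains $r$ disjoint intervals $(i,i+\ell]$ such that $f$ is not
an identity of the permutation module on the last level of the local tower. Then
$\dim V\le(1-p^{-\ell})^r\,|\Omega_{e-1}|$.
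\end{lemma}

\begin{proof}
For $v\in\Omega_i$ with $i\le e-1$, let $V_v$ be the space of restrictions of the
functions in $V$ to the descendants of $v$. The number $c_i=|\Omega_i|\dim V_v$
does not depend on $v$, and
$$
\dim V=c_0\le c_1\le\dots\le c_{e-1}\le|\Omega_{e-1}|.
$$
It suffices to show that $c_i\le(1-p^{-\ell})c_{i+\ell}$ for each of the given
intervals.

Let $\Delta$ be the set of descendants of $v\in\Omega_i$ in $\Omega_{i+\ell}$. Then
$V_v$ is an $H_v$-submodule of $W=\bigoplus_{u\in\Delta}V_u$. The module $W$ is
induced from the $H_u$-module $V_u$, whose composition factors are trivial because
$H_u$ is a $p$-group. Hence $W$ has a series with $\dim V_u$ factors, each
isomorphic to the permutation module $\F_p\Delta$. Choose $\ov g\in H_v^k$ such
that $f[\ov g]$ is non-zero on $\F_p\Delta$. The kernel of $f[\ov g]$ on $W$ has
dimension at most
$$
(|\Delta|-1)\dim V_u\le(1-p^{-\ell})\dim W.
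$$
This kernel contains $V_v$, which is a quotient of the $H_v$-module $V$.
Multiplication by $|\Omega_i|$ gives the required inequality.
\end{proof}

\begin{prop}\label{noidentity}
For $\delta>0$ and $n\ge0$ there is an integer $h_0(p,\delta,n)\ge1$ with the
following property. If a $p$-tower has height $h\ge h_0(p,\delta,n)$ and
$\sum_d\beta_d\ge\delta h$, then $M_h$ has no non-zero identity of order at most
$n$.
\end{prop}

\begin{proof}
The substitution $\ov g=(1,\dots,1)$ shows that an identity has no constant term.
This settles the case $n=0$. Let $n\ge1$ and $\ell=h_0(p,\delta/4,n-1)$, and assume
that $f=\sum_iX_if_i$ is a non-zero identity of $M_h$ of order at most $n$. One of
the $f_i$, say $f'$, is non-zero of order at most $n-1$.

Let $e$ be the last level with $\beta_e\ge\delta/2$. Cut $\{1,\dots,e-1\}$ into as
many consecutive intervals of length $\ell$ as possible. At most $\ell$ of the
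levels $1,\dots,e$ are left over. Call an interval \emph{rich} if its densities
have sum at least $\delta\ell/4$, and let $r$ be the number of rich intervals.
The levels after $e$ contribute at most $\delta h/2$ to $\sum_d\beta_d$, and the
intervals which are not rich contribute at most $\delta h/4$. Since all densities
are at most $1$, we get
$$
(r+1)\ell\ge\delta h/4 .
$$

By induction, $f'$ is not an identity of the permutation module on the last level
of the local tower of a rich interval. On the other hand, $f$ is an identity of
the submodule $M_e$ of $M_h$. Applying Lemma \ref{drop} to $f'$ and to the module
$V$ from Lemma \ref{derive}, we obtain
$$
\delta/2\le\beta_e=\frac{\dim V}{|\Omega_e|}\le(1-p^{-\ell})^r .
$$
Thus $r$, and with it $h$, is bounded in terms of $p$, $\delta$ and $n$.
\end{proof}

\begin{lemma}\label{variety}
Let $Q$ be a finite $p$-group with $k$ generators, and let $\delta>0$. There exists
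$h\ge1$ such that, for every $R\le\Gamma(p)_h$ with $\tau(R)\ge\delta h$, the group
$Q$ is a section of the direct product of $|R|^k$ copies of $R$.
\end{lemma}

\begin{proof}
Choose $n$ such that the augmentation ideal $I$ of $\F_pQ$ satisfies $I^{n+1}=0$,
and let $h=h_0(p,\delta,n)$. By Lemma \ref{orbit} and Proposition
\ref{noidentity}, the group $R$ has a module $M$ with no non-zero identity of order
at most $n$.

Let $w(x_1,\dots,x_k)$ be a law in $R$. Replace each $x_i^{-1}$ by $x_i^{q-1}$, where
$q=|R||Q|$. This does not change the values of $w$ in $R$ or in $Q$, so we may
assume that $w$ involves no inverses. Then $f=w(1+X_1,\dots,1+X_k)-1$ is an
identity of $M$, and all its monomials have degree greater than $n$. For
$\ov g\in Q^k$ it follows that $w(\ov g)-1=f[\ov g]\in I^{n+1}=0$. So $w$ is a law
in $Q$.

Evaluation at all tuples in $R^k$ maps the free group of rank $k$ to the product
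of $|R|^k$ copies of $R$. The kernel consists of laws of $R$, and therefore $Q$ is
a quotient of the image.
\end{proof}

\section{Proof of the main theorems}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem C]
Let $B=n^2(2/\beta)^n$. We claim that, if exactly $s$ of the levels $1,\dots,d$ are
$\beta$-thick, then
\begin{equation}\label{solve}
a_d(j)\le2^{-s}(1+2Bs)^{j-1}\qquad\text{for }\ 1\le j\le n.
\end{equation}
This is clear for $d=0$, and by \eqref{mono} it is preserved at a level which is
not thick. Suppose that it holds for $d$ and that level $d+1$ is thick.
Proposition \ref{step} gives $a_{d+1}(1)\le2^{-s-1}$, and for $j\ge2$ it gives
$$
a_{d+1}(j)\le2^{-s-1}(1+2Bs)^{j-2}(1+2Bs+2B)\le2^{-s-1}\big(1+2B(s+1)\big)^{j-1}.
$$
This proves \eqref{solve}.

From $2^{t/(2n)}\ge1+t/(3n)$ we get $1+2Bt\le6Bn\,2^{t/(2n)}$. Moreover,
$6n^3\le8^n$, so that $6Bn\le(16/\beta)^n$. Consequently
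$$
a_h(n)\le(16/\beta)^{n(n-1)}\,2^{-t/2},
$$
and (i) follows. For $i<j$, the equality $\omega w_i(\ov g)=\omega w_j(\ov g)$ says
that $(y_{i+1}\cdots y_j)(\ov g)$ fixes $\omega w_i(\ov g)$. By Lemma \ref{reroot}
this has probability at most $a_h(n)$. There are $\binom{n+1}2\le(16/\beta)^n$ such
pairs, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that the fiber over $z\in G$ has measure $\rho$, and fix $h$. Lemma
\ref{orbit} provides a leaf $\omega\in\Omega_h$ whose tower for $G_h$ has densities
$\beta_d$ with $\sum_d\beta_d\ge\tau(G_h)$. Let $t(\beta)$ be the number of
$\beta$-thick levels of this tower. Haar measure induces the uniform distribution
on $G_h^k$, so $\omega w(\ov g)=\omega z$ with probability at least $\rho$. By
Theorem C,
$$
t(\beta)\le2n^2\log_2(16/\beta)+2\log_2(1/\rho)\qquad\text{for }\ 0<\beta\le1 .
$$
Hence
$$
\tau(G_h)\le\sum_d\beta_d=\int_0^1t(\beta)\,d\beta
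\le2n^2\Big(4+\frac1{\ln2}\Big)+2\log_2(1/\rho).
$$
Since $4+1/\ln2<11/2$, the first assertion follows by letting $h$ tend to
infinity. For a law we have $\rho=1$, and Lemma \ref{compare} gives the other two.
\end{proof}

\begin{proof}[Proof of Theorem A]
Lemma \ref{compare} shows that $\tau(G)=\infty$. By Theorem B, the solutions of
$w(\ov g)=1$ form a null set in $G^k$ for each non-trivial word $w$. In particular,
$w$ is not a law. As there are only countably many words, almost every tuple
satisfies no non-trivial relation.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $Q$ be a finite $p$-group with $k$ generators, and put
$\kappa_d=p^{-d}\log_p|K_d(G)|$. By Lemma \ref{compare} and \eqref{pbase}, there is
$\delta>0$ such that $\kappa_1+\dots+\kappa_D\ge4\delta D$ for all large $D$. Choose
$h$ for $Q$ and $\delta$ as in Lemma \ref{variety}, and write $P=\Gamma(p)_h$. Let
$s$ be the number of subgroups of $P$, and fix an integer $r$ with
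$\delta r\ge s|P|^k$. There are infinitely many $i$ such that
$$
\kappa_{i+1}+\dots+\kappa_{i+h}\ge3\delta h,
$$
and we select one for which $p^{-i}\,r\log_p|P|\le\delta h$.

Let $N$ be the kernel of $G_{i+h}\to G_i$. It acts on the subtree of height $h$ at
each $v\in\Omega_i$. For $A\subseteq\Omega_i$ with $|A|<r$, let $N_A$ be the
subgroup of $N$ acting trivially on the subtrees at the vertices of $A$, and let
$N_A^v\le P$ be the group which it induces on the subtree at $v$. We have
$|N:N_A|\le|P|^r$. For $i<d\le i+h$, the layer $K_d(N_A)$ therefore has index at
most $|P|^r$ in $K_d(N)=K_d(G)$, and it embeds in $\prod_vK_{d-i}(N_A^v)$. It
follows that
$$
\frac1{p^i}\sum_{v\in\Omega_i}\tau(N_A^v)\ \ge\
\sum_{d=i+1}^{i+h}\Big(\kappa_d-\frac{r\log_p|P|}{p^d}\Big)\ \ge\ 2\delta h .
$$
Since $\tau(N_A^v)\le h$, a proportion at least $\delta$ of the vertices $v$ satisfy
$\tau(N_A^v)\ge\delta h$.

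Now choose $v_1,\dots,v_r\in\Omega_i$ uniformly and independently. Put
$A_j=\{v_l\mid l\ne j\}$ and $R_j=N_{A_j}^{v_j}$. Each index $j$ satisfies
$\tau(R_j)\ge\delta h$ with probability at least $\delta$. So, for some choice, the
set $J$ of these indices has size at least $\delta r$. For $j\in J$ we have
$R_j\ne1$, whence $v_j\notin A_j$. The group induced by $N$ on the union of the
subtrees at the $v_j$ $(j\in J)$ thus contains the direct product
$\prod_{j\in J}R_j$. By the choice of $r$, some subgroup $R$ of $P$ occurs at least
$|P|^k$ times among the factors. Lemma \ref{variety} shows that $Q$ is a section of
$G_{i+h}$, and hence a continuous quotient of an open subgroup of $G$.

Finally, a pro-$p$ identity of $G$ would hold in all these sections. This is
impossible, because every non-trivial element of a free pro-$p$ group survives in
some finite $p$-group.
\end{proof}

\end{document}
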